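\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathscr A}}
\newcommand{\cC}{{\mathscr C}}
\newcommand{\cD}{{\mathscr D}}
\newcommand{\cF}{{\mathscr F}}
\newcommand{\cN}{{\mathscr N}}
\newcommand{\cO}{{\mathscr O}}
\newcommand{\cU}{{\mathscr U}}
\newcommand{\cY}{{\mathscr Y}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\Mbar}{\overline{\mathscr M}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{clm}[thm]{Claim}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
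\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{expl}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The canonical zero-cycle of a fibred Calabi--Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

On a projective $K3$ surface all points lying on rational curves are rationally equivalent. Beauville and Voisin~\cite{BV} showed that every intersection of two divisors, and also the second Chern class, is a multiple of the class of such a point. Does a Calabi--Yau variety of higher dimension have a $0$-cycle with similar properties? An example of Beauville~\cite{Beauville} shows that on a Calabi--Yau threefold the ring generated by divisors need not inject into cohomology. That failure takes place among $1$-cycles, and the $0$-cycles obtained by intersecting cycles of positive codimension are still expected to be proportional to one another; see the introduction of~\cite{Bazhov} for intersections of divisors.

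Voisin~\cite{Voisin} proved this proportionality for Calabi--Yau hypersurfaces in projective space, and Fu~\cite{Fu} for general complete intersections. Bazhov~\cite{Bazhov} treated intersections of divisors on general anticanonical hypersurfaces in homogeneous varieties. Laterveer and Vial dealt with the Cynk--Hulek varieties~\cite{LV1} and with hypersurfaces that are quotient varieties~\cite{LV2}. Each of these proofs starts from an explicit description of the variety. Our result requires only the existence of a fibration.

\begin{thm}\label{thm:main}
Let $X$ be a Calabi--Yau threefold which has a genus one fibration or a $K3$ fibration, or is birational to such a Calabi--Yau threefold. Then there is a class $o_X\in\CH_0(X)$, represented by a point, with the following properties.
\begin{enumerate}
\item $\CH^1(X)$ is spanned over $\QQ$ by surfaces all of whose points have class $o_X$.
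\item $D\cdot Z=\deg(D\cdot Z)\,o_X$ for all $D\in\CH^1(X)$ and $Z\in\CH^2(X)$.
\item $c_3(X)=\chi_{\rm top}(X)\,o_X$.
\item Every point lying on a rational curve of $X$ has class $o_X$.
\end{enumerate}
\end{thm}

We do not assume that $X$ is general or that the fibration has a section, and the singular fibres and the degree of the $K3$ fibres are arbitrary. Fibrations are very common among the known examples: more than $99\%$ of the $7890$ configurations of complete intersection Calabi--Yau threefolds in products of projective spaces are genus one fibred~\cite{AGGL}. We do not settle the question for all Calabi--Yau threefolds. The theorem says nothing when the Picard number is $1$, or when the only fibrations are in abelian surfaces.

Here is an outline of the argument. The essential statement is Item~(1). Let $X\to\PP^1$ be a $K3$ fibration, with fibre $F$. The rational curves in the fibres sweep out surfaces whose points are all rationally equivalent, and these surfaces span $\CH^1(X)$ modulo components of fibres. The difficulty lies in the class of $F$ itself, since the points of a general fibre are not rationally equivalent in $X$. Let $L$ be sufficiently ample on the fibres, let $P\to\PP^1$ be the $\PP^g$-bundle parametrizing the curves in $|L|_F|$, and let $\EE$ be its Hodge bundle. The curves parametrized by the $1$-cycle $c_g(\EE)$ sweep out the divisor class
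\begin{equation}\label{eq:intro}
\chi(L|_F)\,L+\bigl(\chi(L|_F)^2-\chi(L)\bigr)F.
\end{equation}
As $L$ runs through the multiples of a fixed divisor, the span of these classes contains $F$. So it is enough to represent~\eqref{eq:intro} by surfaces whose points have class $o_X$.

This is a consequence of a general property of the top Chern class of the Hodge bundle. On $\Mbar_{g,2}$ the class $(-1)^g\lambda_g$ is the value at $k=0$ of the double ramification cycle $\DR_g(k,-k)$, which is a polynomial in $k$ by~\cite{JPPZ,Pixton,Spelier}. Hence $\lambda_g$ is supported on a locus where the difference of the two marked points is torsion in $\CH_0$ of the curve. The curves parametrized by $P$ may be reducible and non-reduced, and stable reduction changes their Hodge bundle. We control the change by MacPherson's graph construction and an induction on the geometric genus. For a genus one fibration we apply the same result to a singular Weierstrass model of the Jacobian.

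Several of the ingredients have precedents. Huybrechts and Voisin~\cite{Huybrechts} use torsion points on families of curves to produce constant cycle curves on a $K3$ surface. Pandharipande and Yin~\cite{PY} transfer relations on moduli spaces of stable curves to families of $K3$ surfaces. The comparison between $0$-cycles on a genus one fibration and on its Jacobian is due to Bloch, Kas and Lieberman~\cite{BKL}, and the Weierstrass models that we need appear in the work of Gross~\cite{Gross}.

Section~\ref{sec:hodge} contains the result on Hodge bundles. We treat $K3$ fibrations in Section~\ref{sec:k3} and genus one fibrations in Section~\ref{sec:ell}. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:end}.

\bigskip
\noindent
{\bf Conventions and notation:} The ground field is $\CC$, and varieties are integral. A point is closed unless it is called generic or geometric. Chow groups have rational coefficients. An \emph{alteration} is a surjective generically finite morphism of projective varieties.

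A \emph{Calabi--Yau threefold} is a smooth projective threefold $X$ with $\omega_X\cong\cO_X$ and $H^1(\cO_X)=0$; then $H^2(\cO_X)=0$ as well. A \emph{genus one fibration} is a morphism onto a normal projective surface whose general fibre is a smooth connected curve of genus $1$. A \emph{$K3$ fibration} is a morphism onto a smooth curve, necessarily $\PP^1$, whose general fibre is a $K3$ surface.

\section{The Hodge bundle of a family of singular curves}\label{sec:hodge}

\subsection{Constant subsets}
In this section $W$ is a projective variety, possibly singular, and $o\in\CH_0(W)$ is a class of degree $1$.

\begin{dfn}
Let $Y$ be a projective scheme with a morphism $q\colon Y\to W$. A closed subset $Z\subset Y$ is \emph{$o$-constant} if $[q(y)]=o$ for every point $y\in Z$. We denote by $\CH(Y)_o\subset\CH(Y)$ the span of the classes of $o$-constant subvarieties. If $Y=W$, then $q$ is understood to be the identity.
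\end{dfn}

It suffices to check the condition on a dense open subset of $Z$. Indeed, any point of $Z$ lies in the image of a smooth projective curve which meets that open subset, and on the curve a point can be moved off any finite set. The subspaces $\CH(Y)_o$ are preserved by Chern classes of vector bundles, and by push-forward along morphisms over $W$. In particular, to prove that $c_i(\cF)\cap[Y]\in\CH(Y)_o$ for a vector bundle $\cF$ on a variety $Y$, we may replace $Y$ by an alteration.

\begin{clm}\label{clm:fibres}
Let $f\colon Y'\to Y$ be a surjective morphism of projective schemes such that $\CH_0(f^{-1}(y))\cong\QQ$ for every point $y\in Y$. Then $f_*\colon\CH_0(Y')\to\CH_0(Y)$ is an isomorphism.
\end{clm}
\begin{proof}
Send $y\in Y$ to the class of any point above it. Given an integral curve in $Y$, choose an integral curve in $Y'$ which maps onto it, say with degree $e$. The divisor of a rational function on the first curve is sent to $1/e$ times the divisor of its pull-back to the second. Thus we have defined an inverse of $f_*$.
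\end{proof}

A rational map $\varphi\colon X\dra W$ from a smooth projective variety induces a map $\varphi_*\colon\CH_0(X)\to\CH_0(W)$, because $\CH_0$ is a birational invariant of smooth projective varieties.

\begin{clm}\label{clm:indet}
Suppose that some ample Cartier divisor on $W$, not necessarily effective, has $o$-constant support. If $x$ is a point of indeterminacy of $\varphi$, then $\varphi_*[x]=o$.
\end{clm}
\begin{proof}
The total transform of $x$ contains a curve, all of whose points have class $\varphi_*[x]$. This curve meets the support of the ample divisor.
\end{proof}

\subsection{Statement of the result}

\begin{hyp}\label{hyp:curves}
We are given a projective variety $P$, a closed subscheme $\cC\subset W\times P$ flat over $P$, and an $o$-constant closed subset $R\subset W$. Every geometric fibre $C$ of $\cC\to P$ satisfies the following:
\begin{enumerate}
\item $C$ has pure dimension $1$, $h^0(\cO_C)=1$ and $h^1(\cO_C)=g$;
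\item every irreducible component of $C$ meets $R$.
\end{enumerate}
\end{hyp}

Let $q\colon\cC\to W$ and $\pi\colon\cC\to P$ be the projections. The sheaf $R^1\pi_*\cO_{\cC}$ is locally free of rank $g$, and its formation commutes with base change. Its dual $\EE$ is the \emph{Hodge bundle} of the family. The aim of this section is the following result.

\begin{prp}\label{prp:hodge}
If Hypothesis~\ref{hyp:curves} holds, then $c_g(\pi^*\EE)\cap\gamma\in\CH(\cC)_o$ for every $\gamma\in\CH(\cC)$.
\end{prp}

We first prove the analogous statement for stable maps.

\subsection{Families of stable maps}
Let $h\ge1$ and $k\in\ZZ$. The double ramification cycle $\DR_h(k,-k)\in\CH^h(\Mbar_{h,2})$ is the push-forward of the virtual class of the space of stable maps to rubber $\PP^1$ with ramification data $(k,-k)$, see \cite[\S0.2.4]{JPPZ}. We need two facts about it.
\begin{enumerate}
\item[(a)] $\DR_h(0,0)=(-1)^h\lambda_h$, where $\lambda_h$ is the top Chern class of the Hodge bundle \cite[\S0.5.3]{JPPZ}.
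\item[(b)] The function $k\mapsto\DR_h(k,-k)$ on $\ZZ$ is a polynomial with coefficients in $\CH^h(\Mbar_{h,2})$. This was deduced from the formula of~\cite{JPPZ} by Pixton~\cite{Pixton}, using ideas of Zagier, and by Spelier~\cite{Spelier}.
\end{enumerate}

\begin{lmm}\label{lmm:stable}
Let $Y$ be a smooth projective variety. Let $\varpi\colon\cD\to Y$, $f\colon\cD\to W$ be a family of stable maps of genus $h$, with two markings $s_1,s_2\colon Y\to\cD$, and let $\HH:=(R^1\varpi_*\cO_{\cD})^{\vee}$. Suppose that $f(s_2(Y))$ is $o$-constant. Then $c_h(\HH)\cap[Y]\in\CH(Y)_o$, where $Y$ maps to $W$ by $f\circ s_1$.
\end{lmm}
\begin{proof}
If $h=0$, the two markings are rationally equivalent on every fibre, and so $Y$ is $o$-constant. Assume that $h\ge1$, and for $k\ge1$ let $Z_k\subset\Mbar_{h,2}$ be the image of the space of rubber maps. It is a closed subset. We claim that
\begin{equation}\label{eq:rubber}
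[x_1]=[x_2]\ \text{ in }\CH_0(D)\qquad\text{for all }(D,x_1,x_2)\in Z_k.
\end{equation}
In fact $D$ is the stabilization of a nodal curve $D'$ with a map to a chain of projective lines. The fibres over the two end points of the chain are $kx_1$ and $kx_2$. The points above a node of the chain are nodes of $D'$, and at each of them the two branches have the same multiplicity. The coordinate on each line of the chain pulls back to a rational function on the subcurve lying over that line, invertible at the generic points. The divisors of these functions add up to $kx_1-kx_2$, which proves~\eqref{eq:rubber}.

By (a), (b) and Lagrange interpolation, $\lambda_h$ is a linear combination of the classes $\DR_h(k,-k)$ with $1\le k\le N$, for some $N$. Hence it vanishes on the complement of $Z:=Z_1\cup\ldots\cup Z_N$. Let $\mu\colon Y\to\Mbar_{h,2}$ be the moduli map. We have $c_h(\HH)=\mu^*\lambda_h$, so $c_h(\HH)\cap[Y]$ is represented by a cycle supported on $\mu^{-1}(Z)$. For $y\in\mu^{-1}(Z)$, the stabilization map of $\cD_y$ is an isomorphism on $\CH_0$ by Claim~\ref{clm:fibres}. Thus~\eqref{eq:rubber} gives $[s_1(y)]=[s_2(y)]$ in $\CH_0(\cD_y)$. Applying $f_*$, we find that $\mu^{-1}(Z)$ is $o$-constant.
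\end{proof}

\subsection{Proof of Proposition~\ref{prp:hodge}}
Let $t$ be a geometric point of $P$, and let $\wt\Gamma$ be the normalization of a reduced irreducible component $\Gamma$ of $\cC_t$. Since $\cC_t$ has dimension $1$, the pull-back
\[
H^1(\cO_{\cC_t})\lra H^1(\cO_{\wt\Gamma})
\]
is surjective. Let $N(\Gamma)\subset\EE_t$ be the annihilator of its kernel. The dimension of $N(\Gamma)$ is the genus of $\wt\Gamma$.

The proposition is the special case of the next lemma in which $Y$ is a subvariety of $\cC$, $\cA=0$ and $\cF=\EE_Y$. The extra generality is needed for the induction.

\begin{lmm}\label{lmm:induction}
Assume Hypothesis~\ref{hyp:curves}. Let $u\colon Y\to\cC$ be a morphism from a projective variety, and let $\cC_Y$, $\EE_Y$ be the pull-backs of $\cC$, $\EE$ by $\pi\circ u$. Let $\cA$ be a vector bundle on $Y$, and let $\cF\subset\EE_Y\oplus\cA$ be a subbundle. Let $y$ be the geometric generic point of $Y$. Suppose that $\cC_y$ has an irreducible component $\Gamma$ such that
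\begin{equation}\label{eq:contains}
q(u(y))\in\Gamma,\qquad N(\Gamma)\oplus0\subset\cF_y.
\end{equation}
Then $c_{\rm top}(\cF)\cap[Y]\in\CH(Y)_o$, where $Y$ maps to $W$ by $q\circ u$.
\end{lmm}
\begin{proof}
We use induction on the genus $h$ of $\wt\Gamma$. If $q(u(Y))\subset R$, then $\CH(Y)_o=\CH(Y)$, so we assume that this is not the case. Choose $x_1\in\wt\Gamma$ above $q(u(y))$, and $x_2\in\wt\Gamma$ above a point of $R$. These are distinct, and $(\wt\Gamma,x_1,x_2)\to W$ is a stable map. The stack of stable maps of given genus and degree is proper. So after an alteration we may assume that $Y$ is smooth, and that this stable map extends to a family $(\cD\to Y,s_1,s_2,f)$. Then $f\circ s_1=q\circ u$ and $f(s_2(Y))\subset R$. By Lemma~\ref{lmm:stable},
\begin{equation}\label{eq:H}
c_h(\HH)\cap[Y]\in\CH(Y)_o.
\end{equation}

The scheme $\cD$ is integral, so the morphism $\cD\to W\times Y$ factors through $\cC_Y$. The transpose of the pull-back on $H^1$ of the structure sheaves is a map of vector bundles
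\[
\phi\colon\HH\lra\EE_Y,
\]
and $\phi_y$ is an isomorphism onto $N(\Gamma)$. After blowing up $Y$, we may assume that $N(\Gamma)$ extends to a subbundle $\cN\subset\EE_Y$ of rank $h$. Then $\phi$ factors through $\cN$, and $\cN$ is a subbundle of $\cF$, because both inclusions hold at the generic point. Since $c_{\rm top}(\cF)=c_{\rm top}(\cF/\cN)\,c_h(\cN)$, it suffices to prove that
\begin{equation}\label{eq:N}
c_h(\cN)\cap[Y]\in\CH(Y)_o.
\end{equation}
For $h=0$ this is the same as~\eqref{eq:H}.

For $h>0$ we compare $\HH$ and $\cN$ by the graph construction \cite[\S18.1]{Fulton}. Let $\tau\colon G\to Y$ be the Grassmann bundle of $h$-dimensional subspaces of $\cN\oplus\HH$, with tautological subbundle $\cU$. For $t\in\CC$ the graph $\{(t\phi(v),v)\mid v\in\HH\}$ is a section of $\tau$. Together these sections give an embedding $Y\times{\mathbb A}^1\to G\times\PP^1$; let $\cY$ be the closure of its image.

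The fibre $\cY_0$ is the section $0\oplus\HH$. Over the open subset of $Y$ where $\phi\colon\HH\to\cN$ is invertible, the graph tends to $\cN\oplus0$ as $t\to\infty$. Thus
\[
[\cY_\infty]=[V_0]+\sum_{j\ge1}m_j[V_j],
\]
where $V_0$ is the section $\cN\oplus0$, and $\det\phi$ vanishes on $\tau(V_j)$ for $j\ge1$. The cycles $[\cY_0]$ and $[\cY_\infty]$ are rationally equivalent on $G$. Capping with $c_h(\cU)$ and pushing forward to $Y$, we get
\begin{equation}\label{eq:graph}
c_h(\HH)\cap[Y]=c_h(\cN)\cap[Y]+\sum_{j\ge1}m_j\,\tau_*\bigl(c_h(\cU)\cap[V_j]\bigr).
\end{equation}
Let $s:=1/t$. On $\cY\setminus\cY_0$ the map $v\mapsto(\phi(v),sv)$ takes values in $\cU$, because it does so on the dense open subset where $s\ne0$. Hence
\begin{equation}\label{eq:image}
\im\phi\oplus0\subset\cU\quad\text{at every geometric point of }\cY_\infty.
\end{equation}

Fix $j\ge1$, and let $z$ be the geometric generic point of $V_j$, which we also regard as a geometric point of $Y$. The map $f\colon\cD_z\to\cC_z$ is non-constant, and $\cD_z$ is connected. So some irreducible component $D'$ of $\cD_z$ maps onto an irreducible component $\Gamma'$ of $\cC_z$ containing $f(s_1(z))=q(u(z))$. The two compositions
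\[
H^1(\cO_{\cC_z})\overset{\phi_z^{\vee}}{\lra}H^1(\cO_{\cD_z})\lra H^1(\cO_{\wt D'}),
\qquad
H^1(\cO_{\cC_z})\lra H^1(\cO_{\wt\Gamma'})\lra H^1(\cO_{\wt D'})
\]
are equal. The last arrow is injective, since $\wt D'\to\wt\Gamma'$ is a finite map of smooth curves in characteristic $0$. It follows that $\ker\phi_z^\vee$ maps to zero in $H^1(\cO_{\wt\Gamma'})$, that is,
\[
N(\Gamma')\subset\im\phi_z.
\]
This has two consequences. First, $\wt\Gamma'$ has genus less than $h$, because $\det\phi_z=0$. Second, by~\eqref{eq:image}, the subbundle $\cU|_{V_j}\subset\EE_{V_j}\oplus\HH_{V_j}$ and the component $\Gamma'$ satisfy~\eqref{eq:contains}. By the inductive hypothesis $c_h(\cU)\cap[V_j]\in\CH(V_j)_o$. Now~\eqref{eq:N} follows from~\eqref{eq:H} and~\eqref{eq:graph}.
\end{proof}

\section{Threefolds fibred in $K3$ surfaces}\label{sec:k3}

\subsection{Statement of the result}

\begin{prp}\label{prp:k3}
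Let $X$ be a Calabi--Yau threefold with a $K3$ fibration $\rho\colon X\to\PP^1$. There is a class $o\in\CH_0(X)$ of degree $1$ such that $\CH_2(X)=\CH_2(X)_o$ and $c_3(X)\in\QQ o$.
\end{prp}

The proof is in Subsection~\ref{subsec:k3proof}. It uses the following properties of a projective $K3$ surface $S$.
\begin{enumerate}
\item[(a)] Every ample linear system on $S$ contains a divisor whose components are rational curves (Bogomolov and Mumford, see the appendix of~\cite{MM}).
\item[(b)] All points lying on rational curves have the same class $o_S\in\CH_0(S)$, and every product of two divisor classes is a multiple of $o_S$ \cite{BV}.
\end{enumerate}
We also use that $\CH_0$ of an Enriques surface is $\QQ$, see~\cite{BKL}.

\subsection{The class of a fibre}
Here we allow singular threefolds, because they will be needed in Section~\ref{sec:ell}.

\begin{hyp}\label{hyp:k3}
$W$ is a Gorenstein projective threefold with $\omega_W\cong\cO_W$, and $o\in\CH_0(W)$ has degree $1$. We are given a surjective morphism $\rho\colon W\to\PP^1$ and an effective Cartier divisor $R$ on $W$ such that:
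\begin{enumerate}
\item every fibre $F$ of $\rho$ is integral, and $\chi(\cO_F)=2$;
\item $R$ is $\rho$-ample, and its support is $o$-constant.
\end{enumerate}
\end{hyp}

\begin{prp}\label{prp:fibre}
If Hypothesis~\ref{hyp:k3} holds, then $[F]\in\CH_2(W)_o$.
\end{prp}
\begin{proof}
Every fibre $F$ is Gorenstein with trivial dualizing sheaf. Since it is integral, $h^0(\cO_F)=h^2(\cO_F)=1$, and hence $h^1(\cO_F)=0$.

Let $L:=\cO_W(mR)$, with $m$ so large that the restriction of $L$ to each fibre is very ample and has no higher cohomology. Then $E:=\rho_*L$ is a vector bundle, say of rank $g+1$ and degree $e$. Let $P\to\PP^1$ be the bundle of lines in $E$, and let $\cC\subset W\times_{\PP^1}P$ be the zero scheme of the tautological section of $L\otimes\cO_P(1)$. As the fibres of $\rho$ are integral, $\cC$ is a relative Cartier divisor over $P$, and so it is flat over $P$. Serre duality gives $H^i(L^{-1}|_F)=0$ for $i<2$, and therefore $h^0(\cO_C)=1$ for every fibre $C$ of $\cC\to P$. Moreover we have an exact sequence on $P$ (we omit pull-backs)
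\[
0\lra R^1\pi_*\cO_{\cC}\lra R^2\rho_*(L^{-1})\otimes\cO_P(-1)\lra R^2\rho_*\cO_W\lra0.
\]
Let $\Lambda:=\cO_{\PP^1}(2)$, so that $\omega_{W/\PP^1}\cong\rho^*\Lambda$. By relative duality the dual sequence is
\begin{equation}\label{eq:euler}
0\lra\Lambda\lra E\otimes\Lambda\otimes\cO_P(1)\lra\EE\lra0.
\end{equation}
In particular $\EE$ has rank $g$. Since $R$ is $\rho$-ample, it meets every curve in a geometric fibre of $\rho$. Thus Hypothesis~\ref{hyp:curves} holds.

Let $\xi:=c_1(\cO_P(1))$, and let $\epsilon$ be the class of a fibre of $P\to\PP^1$. Then $\epsilon^2=0$, $\deg(\epsilon\xi^g)=1$ and $\deg(\xi^{g+1})=-e$. By~\eqref{eq:euler},
\[
c(\EE)=\bigl((1+\xi)^{g+1}+(e+2g+2)\,\epsilon\,(1+\xi)^g\bigr)(1-2\epsilon).
\]
Therefore
\[
c_g(\EE)=(g+1)\xi^g+g(e+g+1)\,\epsilon\,\xi^{g-1},\qquad
\deg(\xi\cdot c_g(\EE))=g(g+1)-e.
\]
The class of $\cC$ in $W\times_{\PP^1}P$ is $mR+\xi$, and so
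\begin{equation}\label{eq:swept}
q_*\bigl(c_g(\pi^*\EE)\cap[\cC]\bigr)=(g+1)m[R]+\bigl(g(g+1)-e\bigr)[F].
\end{equation}
This class lies in $\CH_2(W)_o$ by Proposition~\ref{prp:hodge}. Substituting $g+1=\chi(L|_F)$ and $e=\chi(L)-\chi(L|_F)$, we get
\[
[R]+a_m[F]\in\CH_2(W)_o,\qquad a_m:=\frac{\chi(L|_F)^2-\chi(L)}{m\,\chi(L|_F)}.
\]
As a function of $m$, $\chi(L|_F)$ is a polynomial of degree exactly $2$, and $\chi(L)$ is a polynomial of degree at most $3$. Hence $a_m\to\infty$. Subtracting two of the above classes with different coefficients $a_m$, we find that $[F]\in\CH_2(W)_o$.
\end{proof}

\begin{expl}
The computation leading to~\eqref{eq:swept} also makes sense for a Weierstrass Calabi--Yau threefold over $\PP^1\times\PP^1$, with $F$ and $L$ the pull-backs of the two rulings. Then $g=1$ and $e=0$, and the result is $2L+2F$. This is one twelfth of the class of the surface swept out by the singular cubics.
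\end{expl}

\subsection{Degenerate fibres}

\begin{lmm}\label{lmm:degenerate}
Let $F$ be a fibre of a $K3$ fibration on a Calabi--Yau threefold. Then one of the following holds:
\begin{enumerate}
\item $F$ is a $K3$ surface with at most rational double points;
\item $F=2S$, where $S$ is birational to an Enriques surface;
\item every irreducible component of $F$ is birationally ruled.
\end{enumerate}
\end{lmm}
\begin{proof}
Let $S$ be a reduced irreducible component of $F$, of multiplicity $m$, and let $\nu\colon\wt S\to S$ be the minimal resolution of its normalization. Then $\omega_S=\cO_S(S)$ and $\omega_{\wt S}=\nu^*\omega_S(-A)$ with $A$ effective. Here $A=0$ only if $S$ is normal with at most rational double points. Since $\cO_S(F)$ is trivial,
\[
-mK_{\wt S}\sim\nu^*(F-mS)+mA.
\]
The fibre $F$ is connected. So if $F$ is reducible or $A\ne0$, the right-hand side is effective and non-zero, and $\wt S$ is birationally ruled. Otherwise $F=mS$, and $K_{\wt S}$ and $\cO_S(S)$ are torsion. Then
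\[
2=\chi(\cO_F)=\sum_{j=0}^{m-1}\chi(\cO_S(-jS))=m\chi(\cO_{\wt S}),
\]
and we are in case (1) or (2).
\end{proof}

\subsection{Proof of Proposition~\ref{prp:k3}}\label{subsec:k3proof}
Let $H$ be an ample divisor on $X$, and set
\[
o:=\frac{H^2\cdot F}{\deg(H^2\cdot F)}.
\]
If $F$ is a fibre of type (1) in Lemma~\ref{lmm:degenerate}, with minimal resolution $\wt F$, then $o$ is the push-forward of $o_{\wt F}$, by (b). In particular $o$ does not depend on $H$.

Apply (a) to the restriction of $H$ to the geometric generic fibre of $\rho$. Let $R$ be the closure in $X$ of the sum of the Galois conjugates of the resulting divisor. Then $R$ meets a general fibre in a union of rational curves, so it is $o$-constant, and
\begin{equation}\label{eq:R}
R\sim nH+V,
\end{equation}
where $n>0$ and $V$ is a combination of components of fibres.

We claim that every fibre $F$ of type (2) or (3) is $o$-constant. In type (2) this holds because $\CH_0(F)\cong\QQ$ and $o$ is supported on $F$. In type (3), write $F=\sum m_iS_i$, and let $v_i$ be the coefficient of $S_i$ in $V$. Let $I$ be the set of those $i$ for which $S_i$ is not $o$-constant, and suppose that $I\ne\emptyset$. Choose $i\in I$ such that $r:=v_i/m_i$ is minimal. Let $\ell$ be a general member of a family of rational curves covering $S_i$. Then $\ell$ is disjoint from $R$ and from the $S_j$ with $j\notin I$, for otherwise $S_i$ would be $o$-constant. Since $F\cdot\ell=0$, Equation~\eqref{eq:R} gives the equality of intersection numbers
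\[
0=R\cdot\ell=nH\cdot\ell+\sum_{j\in I\setminus\{i\}}(v_j-rm_j)\,S_j\cdot\ell.
\]
The right-hand side is positive. This contradiction proves the claim.

It follows that $[F]\in\CH_2(X)_o$ if some fibre has type (2) or (3). If all fibres have type (1), then $V$ is a combination of whole fibres and $R$ is $\rho$-ample, so the same conclusion holds by Proposition~\ref{prp:fibre}. Thus every component of every fibre has its class in $\CH_2(X)_o$. By~\eqref{eq:R} so does $H$. Since $H$ was an arbitrary ample divisor, $\CH_2(X)=\CH_2(X)_o$.

The intersection of a surface with a $1$-cycle is represented on that surface, so $\CH^1(X)\cdot\CH^2(X)\subset\QQ o$. The differential of $\rho$ is a section of $\Omega^1_X(2F)$ which vanishes exactly at the singular points of the fibres. Such a point lies on an $o$-constant fibre, or it is the image of a rational curve on the resolution of a fibre of type (1). In both cases its class is $o$. Hence $c_3(\Omega^1_X(2F))\in\QQ o$. This class differs from $-c_3(X)$ by an element of $F\cdot\CH^2(X)$, and so $c_3(X)\in\QQ o$.
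\qed

\section{Threefolds fibred in curves of genus one}\label{sec:ell}

\subsection{Statement of the result}

\begin{prp}\label{prp:ell}
Let $X$ be a Calabi--Yau threefold with a genus one fibration $X\to B$. There is a class $o\in\CH_0(X)$ of degree $1$ such that $\CH_2(X)=\CH_2(X)_o$ and $c_3(X)\in\QQ o$.
\end{prp}

The proof is in Subsection~\ref{subsec:ellproof}. Let $K:=\CC(B)$, let $X_K$ be the generic fibre, and let $J$ be its Jacobian. A divisor on $X$ is \emph{vertical} if its support does not meet $X_K$. A divisor $D$ on $X$ which has degree $m>0$ on $X_K$ defines an \'etale map of degree $m^2$
\begin{equation}\label{eq:phiD}
\varphi_D\colon X_K\lra J,\qquad x\mapsto\cO_{X_K}(mx-D).
\end{equation}

\subsection{The Weierstrass model}
The model described below is essentially the one used in~\cite{Gross}; we include a construction adapted to our hypotheses.

Fix a non-zero holomorphic $3$-form $\Omega$ on $X$. Choose an equation $y^2=x^3+ax+b$ for $J$. Let $\theta$ be the $1$-form on $X_K$ which corresponds to $dx/y$ under translations, so that $\varphi_D^*(dx/y)=m\theta$. Then $\Omega=\eta\wedge\theta$ for a rational $2$-form $\eta$ on $B$. We set
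\[
\alpha:=a\,\eta^{-4},\qquad\beta:=b\,\eta^{-6}.
\]
A change of equation replaces $(a,b,\eta)$ by $(u^4a,u^6b,u\eta)$, with $u\in K^*$. Hence $\alpha$ and $\beta$ do not depend on the equation. They are rational sections of $\omega_T^{-4}$ and $\omega_T^{-6}$ on any smooth surface $T$ birational to $B$, and they are not both zero.

\begin{lmm}\label{lmm:base}
There is a smooth projective surface $T$ birational to $B$ on which $\alpha$ and $\beta$ are regular, and which is $\PP^2$, a Hirzebruch surface, or an Enriques surface.
\end{lmm}
\begin{proof}
Let $A$ be the local ring of $B$ at the generic point of a prime divisor. Choose the equation of $J$ so that $\eta$ generates $\omega_B$ at that point. Then $\theta$ generates the relative dualizing sheaf of the regular scheme $X_A$ over $A$. In particular $X_A$ is relatively minimal. Its special fibre is not multiple: for a multiple fibre $kF_0$, Kodaira's canonical bundle formula shows that the dualizing sheaf is $\cO((k-1)F_0)$, which is not trivial. So, over the strict henselization of $A$, the scheme $X_A$ has a section and is the minimal regular model of $J$. Thus $dx/y$ is a N\'eron differential, our equation is minimal, and $a,b\in A$. This shows that $\alpha$ and $\beta$ are regular in codimension $1$ on $B$.

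Let $\wt B\to B$ be the minimal resolution. If $\alpha\ne0$, its divisor on $\wt B$ is linearly equivalent to $-4K_{\wt B}$, so it has non-positive degree on every exceptional curve. Its push-forward to $B$ is effective, and hence it is effective by the negativity lemma. The same applies to $\beta$.

We have $h^1(\cO_{\wt B})=h^2(\cO_{\wt B})=0$, because $X$ dominates $\wt B$. If $\wt B$ has non-negative Kodaira dimension, then $K_{\wt B}$ is torsion, as $-12K_{\wt B}$ is effective. In that case $T:=\wt B$ is an Enriques surface. Otherwise $\wt B$ is rational, and we obtain $T$ by contracting $(-1)$-curves.
\end{proof}

Let $p\colon W\to T$ be the projective Weierstrass fibration $y^2=x^3+\alpha x+\beta$ attached to the line bundle $\omega_T^{-1}$. Let $\Sigma\subset W$ be its zero section, a $p$-ample Cartier divisor, and let $\Delta\in|-12K_T|$ be its discriminant. The map $p$ is flat with integral fibres, and it is smooth except at one point of each fibre over $\Delta$. Hence $W$ is normal and Gorenstein. The sheaf $\omega_W$ is trivial, with generator $\Omega_W:=\eta\wedge dx/y$.

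Fix an ample divisor $H$ on $X$, of degree $d$ on $X_K$. Then $\varphi_H$ is a dominant rational map $\varphi\colon X\dra W$, and
\begin{equation}\label{eq:etale}
\varphi^*\Omega_W=d\cdot\Omega.
\end{equation}

\begin{lmm}\label{lmm:chow}
The map $\varphi_*\colon\CH_0(X)\to\CH_0(W)$ is an isomorphism.
\end{lmm}
\begin{proof}
Let $\wt W\to W$ be a resolution, and let $\wt\varphi\colon X\dra\wt W$ be the induced map. Two points of a general fibre of $\wt\varphi$ lie on a smooth curve of genus $1$, and differ there by a torsion class. So $\wt\varphi^*\wt\varphi_*[x]=d^2[x]$ for $x$ in a dense open subset of $X$. Such points generate $\CH_0(X)$. Hence $\wt\varphi_*$ is injective, and it is surjective because $\wt\varphi$ is dominant.

By~\eqref{eq:etale} the form $\Omega_W$ is a constant multiple of the trace of $\Omega$, so it is regular on $\wt W$. Thus $W$ has canonical singularities. The fibres of a resolution of such singularities are rationally chain connected~\cite{HM}, and we conclude by Claim~\ref{clm:fibres}.
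\end{proof}

Since $\CH_0(T)\cong\QQ$, all points of $\Sigma$ have the same class $o\in\CH_0(W)$. We also write $o$ for the corresponding class in $\CH_0(X)$. The singular fibres of $p$ are rational curves which meet $\Sigma$, so $p^{-1}(\Delta)$ is $o$-constant.

\subsection{Divisors on the Weierstrass model}

\begin{lmm}\label{lmm:weier}
With notation as above:
\begin{enumerate}
\item for every divisor $M$ on $T$, a positive multiple of $p^*M$ is linearly equivalent to a Cartier divisor with $o$-constant support;
\item for every $\sigma\in J(K)$, the closure of $\sigma$ in $W$ is $o$-constant.
\end{enumerate}
\end{lmm}
\begin{proof}
Since $W$ is normal, Item (1) says that $[p^*M]\in\CH_2(W)_o$.

Suppose that $T$ is rational. Then $\Delta\ne0$, and the closure of $\sigma$ is a rational surface which meets $p^{-1}(\Delta)$. This gives (2). If $T=\PP^2$, then $\Delta$ spans $\CH^1(T)$, and (1) follows. If $T$ is a Hirzebruch surface, then $\CH^1(T)$ is spanned by $\Delta$ and a fibre $\ell$ of a ruling $T\to\PP^1$. Let $\rho\colon W\to\PP^1$ be the composition of $p$ with the ruling. Each fibre $F=p^{-1}(\ell)$ of $\rho$ is flat over $\ell$ with integral fibres, so it is integral. Moreover $R^1p_*\cO_W\cong\omega_T$ has degree $-2$ on $\ell$, so $\chi(\cO_F)=2$. Since $\Delta\cdot\ell=24$, the divisor $R:=\Sigma+kp^*\Delta$ is $\rho$-ample for $k\gg0$. Thus Hypothesis~\ref{hyp:k3} holds, and Proposition~\ref{prp:fibre} gives $[p^*\ell]\in\CH_2(W)_o$. This proves (1).

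Now suppose that $T=S/\iota$ is an Enriques surface, with $K3$ cover $S$. The pull-backs of $\alpha$ and $\beta$ to $S$ are constant multiples of powers of the holomorphic $2$-form, on which $\iota$ acts by $-1$. Hence $W=(S\times E)/(\iota,-1)$ for an elliptic curve $E$. Write $[s,e]\in\CH_0(W)$ for the class of the image of $(s,e)$. If $s$ lies on a rational curve, then $s$ and $\iota(s)$ are rationally equivalent on $S$, so
\[
[s,e]=[\iota(s),e]=[s,-e].
\]
As $[s,e]+[s,-e]=2[s,0]=2o$, we get $[s,e]=o$. The images of the rational curves of $S$ span $\CH^1(T)$, and (1) follows. Finally, every rational map $S\dra E$ is constant. Therefore $2\sigma=0$, which gives (2).
\end{proof}

\subsection{Proof of Proposition~\ref{prp:ell}}\label{subsec:ellproof}
Choose a birational morphism $\mu\colon X'\to X$, with $X'$ smooth and projective, such that $\psi:=\varphi\circ\mu$ is a morphism. Let $U\subset X$ be the open set of points at which $\varphi$ is defined and takes a value outside $p^{-1}(\Delta)$. By~\eqref{eq:etale}, $\varphi$ is \'etale on $U$.

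If $M$ is sufficiently ample on $T$, then $\Sigma+p^*M$ is ample on $W$. So Lemma~\ref{lmm:weier} allows us to apply Claim~\ref{clm:indet} to $\varphi$. Together with Lemma~\ref{lmm:chow}, this gives:
\begin{equation}\label{eq:complement}
X\setminus U\ \text{ is $o$-constant.}
\end{equation}

Let $D$ be a prime divisor on $X$. We will show that $[D]\in\CH_2(X)_o$. By~\eqref{eq:complement} we may assume that $D$ meets $U$.

Suppose first that $D$ is vertical. Since $\varphi$ is \'etale on $U$, the divisor $D$ dominates $p^{-1}(\Gamma)$ for an irreducible curve $\Gamma\subset T$ not contained in $\Delta$. The effective vertical divisor $D':=\mu_*\psi^*p^*\Gamma$ contains $D$, and its class lies in $\CH_2(X)_o$ by Lemma~\ref{lmm:weier}. Every component of $D'$ which meets $U$ dominates $p^{-1}(\Gamma)$. It therefore contributes a non-rational component to the fibre of $X'\to T$ over the geometric generic point of $\Gamma$. A degeneration of curves of genus $1$ has at most one non-rational component. So all components of $D'$ other than $D$ lie in $X\setminus U$, and $[D]\in\CH_2(X)_o$.

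Suppose now that $D$ has degree $m>0$ on $X_K$, and let $Z\subset X$ be the closure of $\varphi_D^{-1}(0)$. Over the algebraic closure of $K$, the set $\varphi_D^{-1}(0)$ is the orbit under $J[m]$ of a point $x_0$ with $mx_0\sim D$. As a divisor it is linearly equivalent to $m^2x_0$, and hence to $mD$. Thus $mD-Z$ is linearly equivalent to a vertical divisor, and it remains to prove that $Z$ is $o$-constant. Let $\sigma\in J(K)$ be the class of $dD-mH$, and let $x\in Z$ lie over a general point $t\in T$. By~\eqref{eq:phiD} we have $m\varphi(x)=\sigma(t)$ in the group $p^{-1}(t)$. Hence
\[
m\bigl([\varphi(x)]-o\bigr)=[\sigma(t)]-o=0
\]
by Lemma~\ref{lmm:weier}, and $[x]=o$ by Lemma~\ref{lmm:chow}.

We have proved that $\CH_2(X)=\CH_2(X)_o$, and therefore $\CH^1(X)\cdot\CH^2(X)\subset\QQ o$. The morphism $p\circ\varphi\colon U\to T$ is smooth, so the tangent bundle of $U$ has a line subbundle. Hence $c_3(U)\in\CH^1(U)\cdot\CH^2(U)$. By the localization sequence, $c_3(X)$ is the sum of an element of $\CH^1(X)\cdot\CH^2(X)$ and of a $0$-cycle supported on $X\setminus U$. It belongs to $\QQ o$ by~\eqref{eq:complement}.
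\qed

\section{Proof of the main result}\label{sec:end}

Let $X$ be as in Theorem~\ref{thm:main}. Choose a birational map $\varphi\colon X\dra X^+$ to a Calabi--Yau threefold with a $K3$ fibration or a genus one fibration. Let $o\in\CH_0(X^+)$ be the class given by Proposition~\ref{prp:k3} or Proposition~\ref{prp:ell}, and let $o_X\in\CH_0(X)$ be the class with $\varphi_*o_X=o$.

Let $U\subset X$ be the domain of definition of $\varphi$. Since $\varphi$ identifies the nowhere vanishing $3$-forms of $X$ and $X^+$, it is an open immersion on $U$, and the same holds for $\varphi^{-1}$ on its domain. So the complements of $U$ and $\varphi(U)$ have codimension at least $2$. Strict transform then identifies $\CH^1(X^+)$ with $\CH^1(X)$, and takes $o$-constant surfaces to $o_X$-constant surfaces. This proves Item~(1). It also shows that $o_X$ is the class of a point $x_0\in U$.

Item~(2) follows from Item~(1), because $D\cdot Z$ is represented by a $0$-cycle on the support of $D$. If $x$ lies on a rational curve $\Gamma\subset X$ and $H$ is ample, then $H\cdot\Gamma=\deg(H\cdot\Gamma)[x]$. So Item~(2) implies Item~(4).

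Finally, $c_3(X^+)$ is a multiple of $[\varphi(x_0)]$, so $c_3(U)$ is a multiple of $[x_0]$ in $\CH_0(U)$. Hence $c_3(X)$ is the sum of a multiple of $o_X$ and of a $0$-cycle supported on $X\setminus U$. Every point of $X\setminus U$ has class $o_X$ by Claim~\ref{clm:indet}. Thus $c_3(X)\in\QQ o_X$, and taking degrees gives Item~(3).
\qed

\begin{rmk}
The Albanese variety of $X$ is trivial, so the Chow group of $0$-cycles with integer coefficients has no torsion, by Roitman's theorem~\cite{Roitman}. Hence Items (2), (3) and (4) of Theorem~\ref{thm:main} also hold with integer coefficients.
\end{rmk}

\end{document}
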